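\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak h}
\newcommand{\Gal}{\mathcal G}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Value functions and $R$-equivalence]{Value functions on Lie algebras and $R$-equivalence on simple algebraic groups}
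\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use value functions on semisimple Lie algebras to compute the group $G(F)/R$ of $R$-equivalence classes for a family of anisotropic semisimple groups over Henselian fields. This yields a negative answer to the rationality problem for groups of type $E_6$: there are simply connected and adjoint groups of this type over $\C(x,t_1,t_2,t_3)$ that are not even retract rational. We also prove that over any infinite field $F$ the group $G(F)/R$ is solvable, of derived length at most~$6$, for every connected reductive group $G$ with no anisotropic factor of type $E_8$. In particular, the Whitehead group of an isotropic simply connected simple group is always solvable.
\end{abstract}

\maketitle

\section*{Introduction}

One of the best known applications of valuations on division algebras is Platonov's construction \cite{P} of division algebras $D$ with $SK_1(D)\ne1$. Its significance goes beyond algebras. By a theorem of Voskresenski\u\i\ (see \cite{V}), $SK_1(D)$ is the group $G(F)/R$ of $R$-equivalence classes of the algebraic group $G=\SL_1(D)$ over the center $F$ of $D$. Since $G(F)/R$ is trivial when the variety of $G$ is rational, Platonov's examples showed that a simply connected group need not be rational. Hazrat and Wadsworth \cite{HW} later explained such computations by proving that a tame division algebra over a Henselian field has the same $SK_1$ as its associated graded algebra. The gauges of Tignol and Wadsworth \cite{TW}, whose existence and gauge rings were studied by Ferreira and Wadsworth in \cite{FW}, were designed to make graded methods available beyond division algebras.

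It is natural to ask what such methods can say about groups that do not come from associative algebras. For classical groups much is known about $G(F)/R$, through the work of Merkurjev \cite{M} and of Chernousov and Merkurjev \cite{CM1}, \cite{CM2}. For exceptional groups the literature consists mainly of positive results for special forms. Chernousov and Platonov \cite{CP} proved that many isotropic forms are rational. Alsaody, Chernousov, and Pianzola \cite{ACP} and Thakur \cite{Th} proved that $R$-equivalence is trivial on the structure group of an Albert algebra, hence on the adjoint groups of inner type $E_6$ with trivial Tits algebras. \v Cesnavi\v cius \cite{C} recently completed the proof that it is trivial on isotropic simply connected simple groups over fields of cohomological dimension at most~$2$. We know of no previous example of a non-rational group of type $E_6$.

We show in Th.~\ref{thm:E6} that such groups exist, both simply connected and adjoint, over $\C(x,t_1,t_2,t_3)$. Over the iterated Laurent series field $\C(x)((t_1))((t_2))((t_3))$ their groups of $R$-equivalence classes are $\Z/3\Z$ and $(\Z/3\Z)^3$, respectively.

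This comes from a general formula, Th.~\ref{thm:formula}. Let $H$ be a semisimple group over a field $k$ of characteristic~$0$ containing the $p$-th roots of unity, and let an elementary abelian $p$-group $A$ act on $H$ with a finite group $H^A$ of fixed points. Twisting $H$ by a totally ramified extension with group $A$ gives a group $G$ over $F=k((t_1))\ldots((t_r))$. We prove that
\[
G(F)/R\,\cong\,H^A(k)/N,
\]
where $N$ is a subgroup determined by the Galois action on finitely many explicit lattices. The key point is that the Lie algebra of $G$ carries a value function that can be read off from characteristic polynomials, like the valuation on a division algebra, and that this remains true for all the Gauss extensions of the valuation to $F(z)$. A rational curve on $G$ therefore degenerates into a chain of equivariant rational curves lying in cosets of tori of~$H$.

Several ingredients of this argument have precedents. The groups $G$ come from loop groups in the sense of Gille and Pianzola \cite{GP}. Prop.~\ref{prop:bounded} is a form of the Bruhat--Tits--Rousseau boundedness theorem (cf.~\cite{Pr}), proved here directly for the higher rank valuations we need. Degenerating a curve into a chain is the idea behind the specialization of $R$-equivalence \cite{K}. The finite subgroups of $E_6$ and $E_8$ that we use are the Jordan subgroups found by Alekseevski\u\i\ \cite{A}.

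In \S4 we turn from examples to general restrictions. It is a long-standing question whether $G(F)/R$ is abelian for every connected reductive group $G$; see \cite{CT} and \cite{G}. We do not settle this question, but we prove in Th.~\ref{thm:solvable} that, over any infinite field, $G(F)/R$ is solvable unless possibly $G$ has an anisotropic factor of type $E_8$. No isotropy is required of the other factors. (For solvability of the $K_1$-functor of isotropic groups over semilocal rings, see Voronetsky \cite{Vo}.) The proof rests on Th.~\ref{thm:exponent}: for a simple group not of type $A$, the exponent of $G(F)/R$ divides $6$, or $30$ in the excepted case. Our groups of type $E_6$ show that the prime $3$ is needed here, and the example of type $E_8$ in \S5 does the same for the prime~$2$.

\section{Value functions on semisimple Lie algebras}

We begin with some terminology. Semisimple and reductive groups are assumed connected. Let $G$ be a reductive group over an infinite field $F$, and let $z$ be an indeterminate. The elements $g(0)^{-1}g(\infty)$, for $g\in G(F(z))$ defined at $z=0$ and $z=\infty$, form a normal subgroup $RG(F)$ of $G(F)$, and $G(F)/R$ is the factor group. The points $0,\infty$ can be replaced by any two rational points of the projective line. $R$-equivalence is preserved by morphisms of varieties and is compatible with products and Weil restrictions. If $G$ is rational, or merely retract rational, then $G(F')/R=1$ for every field $F'\supseteq F$. For this background see \cite{V} and \cite{G}. We write $[g,h]=ghg^{-1}h^{-1}$.

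In \S\S1--3, $k$ is a field of characteristic $0$ with algebraic closure $\ov k$ and absolute Galois group $\Gal$. Let $H$ be a semisimple $k$-group with Lie algebra $\h$.

Let $K\supseteq k$ be a field with a valuation $w$ that is trivial on $k$. For a $k$-base $(x_j)$ of $\h$, define a $w$-value function $\alpha$ on $\h\otimes_kK$ by
\[
\alpha\big(\textstyle\sum_jx_j\otimes b_j\big)\,=\,\min_j w(b_j).
\]
It does not depend on the base. If $x\ne0$ and $b\in K$ satisfies $w(b)=\alpha(x)$, we call the residue of $b^{-1}x$ a \emph{leading term} of $x$. It is a nonzero element of the Lie algebra obtained from $\h$ by extending scalars to the residue field of $w$.

\begin{lemma}\label{lem:spectral}
Let $x\in\h\otimes_kK$ be nonzero, and let $Z^n+c_1Z^{n-1}+\ldots+c_n$ be the characteristic polynomial of $\ad x$. If a leading term of $x$ is not nilpotent, then $\alpha(x)=\min_i\frac1i\,w(c_i)$.
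\end{lemma}

\begin{proof}
After scaling, we may assume that $\alpha(x)=0$. Then each $w(c_i)\ge0$, and the residues of the $c_i$ are the coefficients of the characteristic polynomial of $\ad\ov x$. By hypothesis they are not all zero.
\end{proof}

The following setup is in force through the end of \S2.

\begin{setup}\label{setup}
Let $p$ be a prime, and suppose $k$ contains a primitive $p$-th root of unity $\zeta$. Let $A\cong(\Z/p\Z)^r$ act on $H$ by $k$-automorphisms, and assume that
\[
\h^A\,=\,0.
\]
Thus, $H^A$ is a finite $k$-group. Fix a base $\psi_1,\ldots,\psi_r$ of $\Hom(A,k^\times)$, and let $A$ act on $k((s_1))\ldots((s_r))$ by $a(s_i)=\psi_i(a)s_i$. In multi-index notation, $a(s^m)=\psi^m(a)s^m$ for $m\in\Z^r$. Let $v$ be the standard valuation on this field, with $v(s^m)=m$, where $\Z^r\subseteq\Q^r$ are ordered lexicographically from right to left. Set $t_i=s_i^p$, and take any field $F$ with
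\[
k(t_1,\ldots,t_r)\,\subseteq\,F\,\subseteq\,k((t_1))\ldots((t_r)).
\]
Then $E=F(s_1,\ldots,s_r)$ is Galois over $F$ with group $A$. Let $V$ be the valuation ring of $v$ on $E$; its residue field is $k$. Let $G$ be the $F$-form of $H$ obtained by twisting by $E/F$. So,
\[
G(F)\,=\,H(E)^A\qquad\text{and}\qquad G(F(z))\,=\,H(E(z))^A,
\]
where $A$ acts simultaneously on $H$ and on $E$, and fixes $z$.

For each character $\chi$ of $A$, let $T_\chi$ be the identity component of $H^{\ker\chi}$. It is trivial if $\chi=1$. In general it is a torus. Indeed, it is reductive, and the cyclic group $A/\ker\chi$ has no nonzero fixed vector on its Lie algebra, whereas an automorphism of finite order of a nonzero semisimple Lie algebra always has one \cite{BM}.

For $\gamma\in\Q^r$, let $w_\gamma$ be the Gauss valuation on $E(z)$ given by
\[
w_\gamma\big(\textstyle\sum_ib_iz^i\big)\,=\,\min_i\big(v(b_i)+i\gamma\big),
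\]
and let $V_\gamma$ be its valuation ring. This valuation is $A$-invariant, and every element of its value group is the value of a monomial in $s_1,\ldots,s_r,z$. Let $n$ be the least positive integer with $m=n\gamma\in\Z^r$. The residue field of $w_\gamma$ is the rational function field $k(u)$, where $u$ is the residue of $s^{-m}z^n$, and
\begin{equation}\label{eq:action}
a(u)\,=\,\chi(a)^{-1}u\quad\text{for all }a\in A,\qquad\text{where }\chi=\psi^m.
\end{equation}
\end{setup}

\begin{lemma}\label{lem:nonilp}
Let $\chi$ be a character of $A$, and let $A$ act on both factors of $\h\otimes_kk(u)$, with $a(u)=\chi(a)^{-1}u$. Then no nonzero eigenvector of $A$ in $\h\otimes_kk(u)$ is nilpotent.
\end{lemma}

\begin{proof}
The eigenspaces of $A$ give a grading of the Lie $k$-algebra $\h\otimes k(u)$ by the characters of $A$. Suppose $e\ne0$ is nilpotent and homogeneous, of degree $\psi$. By the Jacobson--Morozov theorem there is $f$ with $[[e,f],e]=2e$. This equation still holds when $f$ is replaced by its component of degree $\psi^{-1}$; then $h=[e,f]$ is fixed by $A$. By Morozov's lemma \cite[Ch.~VIII, \S11, no.~2]{B}, $e$ and $h$ can be completed to an $\mathfrak{sl}_2$-triple. Hence, the eigenvalues of $\ad h$ are integers.

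Since $\ker\chi$ acts trivially on $k(u)$, we have $h\in\Lie(T_\chi)\otimes k(u)$. The weights of $T_\chi$ on $\h\otimes\ov k$ span the dual space of $\Lie(T_\chi)\otimes\ov k$, and they take integer values at $h$. So the coordinates of $h$ lie in $\ov k\cap k(u)=k$. Thus, $h\in\h^A=0$, contradicting $[h,e]=2e$.
\end{proof}

\begin{proposition}\label{prop:bounded}
For every $\gamma\in\Q^r$ we have $G(F(z))\subseteq H(V_\gamma)$. In particular, $G(F)\subseteq H(V)$.
\end{proposition}

\begin{proof}
Let $\alpha$ be the $w_\gamma$-value function on $\h\otimes E(z)$, and let $\mathfrak g=(\h\otimes E(z))^A$, which is the Lie algebra of $G$ over $F(z)$. For nonzero $x\in\mathfrak g$, form a leading term by dividing $x$ by a monomial. This leading term is an eigenvector of $A$, so it is not nilpotent, by \eqref{eq:action} and Lemma~\ref{lem:nonilp}. By Lemma~\ref{lem:spectral}, $\alpha(x)$ depends only on the characteristic polynomial of $\ad x$. Therefore, for $g\in G(F(z))$,
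\[
\alpha\big(\Ad(g)x\big)\,=\,\alpha(x)\qquad\text{for all }x\in\mathfrak g.
\]
Choose a base $(x_j)$ of $\h$ consisting of eigenvectors of $A$. Each $x_j$ has a multiple $s^{m_j}x_j$ in $\mathfrak g$, so $\alpha(\Ad(g)x_j)=0$. Thus, the matrix of $\Ad(g)$ has its entries in $V_\gamma$, and likewise for $g^{-1}$. The morphism $\Ad\colon H\to\operatorname{GL}(\h)$ is finite and $V_\gamma$ is integrally closed; hence, $g\in H(V_\gamma)$. The last assertion follows as $V_\gamma\cap E=V$.
\end{proof}

Since $A$ acts trivially on the residue field of $V$, reduction modulo the maximal ideal of $V$ now defines the \emph{residue map}
\[
\rho\colon G(F)\,\longrightarrow\,H^A(k).
\]
It is a surjective homomorphism, as it is the identity on the subgroup $H^A(k)$ of $G(F)$.

\section{$R$-equivalence and the residue map}

Our goal in this section is to compute $G(F)/R$ by means of $\rho$. We first determine what becomes of a rational curve under reduction.

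\begin{definition}
Let $\chi$ be a character of $A$. A \emph{$\chi$-path} is an element $f\in H(k(u))$, defined at $u=0$ and $u=\infty$, such that
\[
f(\chi(a)u)\,=\,a(f(u))\qquad\text{for all }a\in A,
\]
where on the right $a$ acts only through $H$. Its endpoints $f(0)$, $f(\infty)$ lie in $H^A(k)$. Let $N$ be the subgroup of $H^A(k)$ generated by the elements $f(0)^{-1}f(\infty)$, for all $\chi$ and all $\chi$-paths $f$.
\end{definition}

\begin{proposition}\label{prop:chain}
$\rho(RG(F))=N$.
\end{proposition}

\begin{proof}
If $f$ is a $\psi^m$-path, then $f(s^{-m}z)$ lies in $G(F(z))$ and has the same endpoints as $f$. Hence, $N\subseteq RG(F)$ and $N\subseteq\rho(RG(F))$.

For the reverse inclusion, take $g\in G(F(z))$ defined at $0$ and $\infty$. Embed $H$ as a closed subvariety of an affine space over $k$, and write each nonzero coordinate of $g\in H(E(z))$ as
\[
\varphi\,=\,\textstyle\big(\sum_ib_iz^i\big)\big/\big(\sum_jc_jz^j\big),\qquad b_i,c_j\in E.
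\]
By Prop.~\ref{prop:bounded}, $w_\gamma(\varphi)\ge0$ for all $\gamma$. Choose $\gamma_1>\ldots>\gamma_d$ in $\Q^r$, with $d\ge1$, including every $\gamma$ for which two nonzero terms of one of these numerators or denominators have the same $w_\gamma$-value. The complement of the $\gamma_l$ consists of open intervals $I_0,\ldots,I_d$, numbered so that $I_{l-1}$ is just above $\gamma_l$ and $I_l$ is just below it. As $\gamma$ varies in $I_l$, the numerator and denominator of $\varphi$ each have a single term of least value, independent of $\gamma$; say these terms are $b_iz^i$ and $c_jz^j$. If $i=j$, then $v(b_i/c_j)\ge0$ and we let $y_l(\varphi)\in k$ be the residue of $b_i/c_j$. Otherwise, let $y_l(\varphi)=0$. Taking $y_l(0)=0$, we obtain points $y_0,\ldots,y_d$ of the affine space. On $I_0$ the selected terms are those of lowest degree, and on $I_d$ they are those of highest degree. Therefore,
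\[
y_0\,=\,\rho(g(0))\qquad\text{and}\qquad y_d\,=\,\rho(g(\infty)).
\]

Let $f_l\in H(k(u))$ be the reduction of $g\in H(V_{\gamma_l})$. We claim that $f_l$ is defined at $0$, with $f_l(0)=y_{l-1}$. Let $b_iz^i$ and $c_jz^j$ be the terms of $\varphi$ selected on $I_{l-1}$. They are the terms of lowest degree among those of least $w_{\gamma_l}$-value. If $w_{\gamma_l}(\varphi)>0$, then both the residue of $\varphi$ and $y_{l-1}(\varphi)$ are $0$. If $w_{\gamma_l}(\varphi)=0$, then
\[
0\,\le\,w_\gamma(\varphi)\,=\,(i-j)(\gamma-\gamma_l)\qquad\text{for }\gamma\in I_{l-1},
\]
so $i\ge j$. The expansion at $u=0$ of the residue of $\varphi$ begins with the residue of $(b_i/c_j)z^{i-j}$. This is a constant times a positive power of $u$ if $i>j$, and is $y_{l-1}(\varphi)$ if $i=j$. The claim follows. In the same way, $f_l$ is defined at $\infty$ and $f_l(\infty)=y_l$.

Since $g$ is $A$-invariant, \eqref{eq:action} shows that each $f_l$ is a $\chi$-path for some $\chi$. Thus, $y_0^{-1}y_d=\prod_{l=1}^df_l(0)^{-1}f_l(\infty)\in N$.
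\end{proof}

The next result plays the role of the congruence theorem for $SK_1$.

\begin{proposition}\label{prop:congruence}
If $v|_F$ is Henselian, then $\ker\rho\subseteq RG(F)$.
\end{proposition}

\begin{proof}
For each $\chi\ne1$, choose a finite generating set of the cocharacter lattice of $T_\chi$ that is stable under $\Gal\times A$. It determines an \'etale $k$-algebra $B_\chi$ with an action of $A$, and an $A$-equivariant surjection of tori $\phi_\chi\colon R_{B_\chi/k}\mathbb G_m\to T_\chi$. Let $B=\prod_\chi B_\chi$, and define a rational map $\phi$ from the vector space $B$ to $H$ by $\phi(b)=\prod_\chi\phi_\chi(1+b_\chi)$, with the factors in a fixed order. Then $\phi$ is $A$-equivariant and $\phi(0)=1$. Its differential at $0$ is onto, since $\Lie(T_\chi)$ contains the $\chi$-eigenspace of $\h$. Let $B'$ be an $A$-stable complement in $B$ to the kernel of this differential. Then $\phi|_{B'}$ is \'etale at $0$.

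Because $V$ is Henselian, $\phi$ induces a bijection from $B'\otimes_kJ(V)$ onto the kernel of $H(V)\to H(k)$, where $J(V)$ is the maximal ideal of $V$. So each $g\in\ker\rho$ equals $\phi(b)$ for a unique $b\in B'\otimes_kJ(V)$, and $b$ is $A$-invariant by uniqueness. Hence, $\phi(zb)\in G(F(z))$. This element takes the values $1$ and $g$ at $z=0$ and $z=1$.
\end{proof}

It remains to make $N$ explicit. Fix $\chi\ne1$, and choose $\theta\in A$ with $\chi(\theta)=\zeta$. Let $X_\chi$ be the lattice of cocharacters of $T_\chi$ over $\ov k$. Since $\theta$ has no nonzero fixed vector on $X_\chi$,
\begin{equation}\label{eq:normzero}
1+\theta+\ldots+\theta^{p-1}\,=\,0\quad\text{on }X_\chi.
\end{equation}
In particular, the finite abelian group $M_\chi=T_\chi(\ov k)^A$ is killed by $p$. For $\lambda\in X_\chi$, set
\[
\varepsilon(\lambda)\,=\,\textstyle\prod_{i=0}^{p-1}(\theta^i\lambda)(\zeta^{-i}).
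\]
By \eqref{eq:normzero}, $\theta(\varepsilon(\lambda))=\varepsilon(\theta\lambda)=\varepsilon(\lambda)$. So, $\varepsilon$ is a $\Gal$-equivariant homomorphism $X_\chi\to M_\chi$ that is constant on $A$-orbits. Let $\Gal_\lambda$ be the stabilizer in $\Gal$ of the set $A\lambda$, and define
\[
\tau(\lambda)\,=\,\textstyle\prod_{\sigma\in\Gal/\Gal_\lambda}\sigma(\varepsilon(\lambda))\ \in\,H^A(k).
\]

\begin{theorem}\label{thm:formula}
In Setup~\ref{setup}, $N$ is the subgroup generated by the elements $\tau(\lambda)$, for $\chi\ne1$ and $\lambda\in X_\chi\setminus\{0\}$. It is normal in $H^A(k)$, and the residue map induces a surjection
\[
G(F)/R\,\longrightarrow\,H^A(k)/N,
\]
which is an isomorphism if $v|_F$ is Henselian.
\end{theorem}

\begin{proof}
In view of Prop.~\ref{prop:chain} and Prop.~\ref{prop:congruence}, only the first assertion needs proof. A $\chi$-path $f$ takes its values in $H^{\ker\chi}$. So $f(0)^{-1}f$ is a $\chi$-path with values in $T_\chi$. We may therefore assume that $\chi\ne1$, $f\in T_\chi(k(u))$, and $f(0)=1$. Over $\ov k$ there is then a unique factorization
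\[
f(u)\,=\,\textstyle\prod_{c\in\ov k^\times}\lambda_c(1-u/c),\qquad\lambda_c\in X_\chi,
\]
with almost all $\lambda_c=0$. By uniqueness, the equation $f(\zeta u)=\theta(f(u))$ gives $\lambda_{\zeta c}=\theta\lambda_c$, and the rationality of $f$ over $k$ gives $\lambda_{\sigma c}=\sigma\lambda_c$ for $\sigma\in\Gal$. Thus, the factors indexed by a coset $c\mu_p$ have product
\begin{equation}\label{eq:elementary}
f_{c,\lambda}(u)\,=\,\textstyle\prod_{i=0}^{p-1}(\theta^i\lambda)\big(1-u/(\zeta^ic)\big),
\end{equation}
with $\lambda=\lambda_c$. By \eqref{eq:normzero}, $f_{c,\lambda}$ is defined at $\infty$, with value $\varepsilon(\lambda)$. Hence, $f(\infty)=\prod_{c\in\ov k^\times/\mu_p}\varepsilon(\lambda_c)$. The stabilizer of $c\mu_p$ in $\Gal$ lies in $\Gal_{\lambda_c}$, so the $\Gal$-orbit of $c\mu_p$ contributes a power of $\tau(\lambda_c)$ to this product. This proves one inclusion.

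Conversely, take $\lambda\ne0$ in $X_\chi$, and let $k'$ be the fixed field of $\Gal_\lambda$. There is a homomorphism $\kappa\colon\Gal_\lambda\to\Z/p\Z$ with $\sigma\lambda=\theta^{\kappa(\sigma)}\lambda$. By Hilbert~90 there is $c\in\ov k^\times$ with $\sigma c=\zeta^{\kappa(\sigma)}c$ for all $\sigma\in\Gal_\lambda$. Then the function $f_{c,\lambda}$ of \eqref{eq:elementary} lies in $T_\chi(k'(u))$. Its norm to $T_\chi(k(u))$ is a $\chi$-path from $1$ to $\tau(\lambda)$.
\end{proof}

\begin{remark}
Let $k=\C$ and $H=\SL_{p^m}$, and let $A\cong(\Z/p\Z)^{2m}$ act through an irreducible representation of the Heisenberg group. Then $G=\SL_1(D)$, where $D$ is a totally ramified tensor product of $m$ symbol algebras of degree $p$. Here $H^A=\mu_{p^m}$ and each $\varepsilon(X_\chi)=\mu_p$. So Th.~\ref{thm:formula} recovers the known formula $SK_1(D)\cong\mu_{p^m}/\mu_p$ for $F$ Henselian (see \cite{HW}).
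\end{remark}

\section{Non-rational groups of type $E_6$}

When $k$ is algebraically closed, $N$ contains all the $\varepsilon(\lambda)$. To make $N$ small we twist $H$ over $k$ by a nonabelian $p$-group that centralizes $A$, in such a way that the products $\tau(\lambda)$ all vanish.

\begin{proposition}\label{prop:criterion}
Let $k_0$ be an algebraically closed field of characteristic $0$, and let $H_0$ be a semisimple $k_0$-group. Let $P$ be a finite $p$-group of inner automorphisms of $H_0$, and let $A$ be a central elementary abelian subgroup of $P$. Suppose that $C=H_0(k_0)^A$ is finite, that $P$ acts trivially on $[P,C]$, and that one of the following holds:
\begin{enumerate}
\item[(i)] $p$ is odd and $A\subseteq[P,P]$;
\item[(ii)] $p=2$, the group $P/A$ is elementary abelian, and for each character $\chi\ne1$ of $A$ the alternating form $\chi([g,h])$ on $P/A$ has rank at least $4$.
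\end{enumerate}
Let $k=k_0(x)$. Then there is an inner form $G$ of $H_0$ over $k(t_1,\ldots,t_r)$, where $p^r=|A|$, such that for each field $F$ as in Setup~\ref{setup} there is a surjection $G(F)/R\to C^P$. It is an isomorphism if $v|_F$ is Henselian.
\end{proposition}

\begin{proof}
By Riemann's existence theorem there is a continuous surjection $\Gal\to P$. Let $H$ be the $k$-form of $H_0$ obtained by twisting by it. As $A$ is central in $P$, it acts on $H$ by $k$-automorphisms, and $\h^A=0$ as $C$ is finite. Let $G$ be the group of Setup~\ref{setup}. Because $k_0$ is algebraically closed, $\Gal$ acts on $H^A(\ov k)=C$ and on each $X_\chi$ through the natural action of $P$. In particular, $H^A(k)=C^P$. By Th.~\ref{thm:formula} it suffices to show that $\tau(\lambda)$ is trivial for each nonzero $\lambda\in X_\chi$.

Write $M_\chi\subseteq C$ additively. It is an $\mathbb F_p[P]$-module, and by hypothesis
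\begin{equation}\label{eq:quadratic}
(g-1)(h-1)M_\chi\,=\,0\qquad\text{for all }g,h\in P.
\end{equation}
Let $P_\lambda\supseteq A$ be the stabilizer of $A\lambda$ in $P$. So, $\tau(\lambda)=\sum_{g\in P/P_\lambda}g\,\varepsilon(\lambda)$. The equation $g\lambda=\theta^{\kappa(g)}\lambda$ defines a character $g\mapsto\zeta^{\kappa(g)}$ of $P_\lambda$ that extends $\chi$. Hence,
\begin{equation}\label{eq:isotropic}
\chi\ \text{ is trivial on }\ A\cap[P_\lambda,P_\lambda].
\end{equation}

In case (i), this shows that $P_\lambda\ne P$. So $P_\lambda$ lies in a normal subgroup $P'$ of index $p$ in $P$. Take $g\in P\setminus P'$. Then $\tau(\lambda)$ lies in
\[
(1+g+\ldots+g^{p-1})M_\chi\,=\,(g-1)^{p-1}M_\chi,
\]
which is $0$ by \eqref{eq:quadratic}. In case (ii), \eqref{eq:isotropic} says that $P_\lambda/A$ is totally isotropic for a form of rank at least $4$. So $P/P_\lambda$ is elementary abelian with a base $g_1,\ldots,g_d$, where $d\ge2$. Then $\tau(\lambda)=(g_1-1)\cdots(g_d-1)\varepsilon(\lambda)=0$, again by \eqref{eq:quadratic}.
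\end{proof}

We now construct the groups $A$ and $P$ for type $E_6$. They appear in \cite{A}, but we need to know how they act on the simply connected group, so we give them explicitly.

Let $\widetilde H_0$ be the simply connected group of type $E_6$ over $k_0$, realized as the group of linear maps preserving the cubic form
\[
\det X_1+\det X_2+\det X_3-\operatorname{tr}(X_1X_2X_3)
\]
on triples of $3\times3$ matrices. Its center $Z$ consists of the scalars of order dividing $3$. The action
\[
(g_1,g_2,g_3)\cdot(X_1,X_2,X_3)\,=\,(g_1X_1g_2^{-1},\ g_2X_2g_3^{-1},\ g_3X_3g_1^{-1})
\]
embeds $L=(\SL_3)^3/\mu_3$ in $\widetilde H_0$, where $\mu_3$ is diagonally embedded. The cyclic permutation $\pi\colon(X_1,X_2,X_3)\mapsto(X_2,X_3,X_1)$ lies in $\widetilde H_0$ and conjugates $(g_1,g_2,g_3)$ to $(g_2,g_3,g_1)$. Recall that as an $L$-module $\Lie(\widetilde H_0)$ is the direct sum of $\Lie(L)$, the tensor product of the three standard representations, and the dual of this tensor product.

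Let $\zeta$ be a primitive cube root of unity. Let $a=\operatorname{diag}(1,\zeta,\zeta^2)$, and let $b\in\SL_3$ be the cyclic permutation matrix with $[a,b]=\zeta$. Consider the following elements of $L$:
\begin{align*}
e\,&=\,(\zeta,1,1),& a_0\,&=\,(a,a,a),& b_0\,&=\,(b,b,b),\\
c\,&=\,(1,\zeta,\zeta^2),& a_1\,&=\,(1,a,a^2),& b_1\,&=\,(1,b,b^2).
\end{align*}
Here $c$ generates $Z$. Since $[a_0,b_0]=(\zeta,\zeta,\zeta)=1$ in $L$, the group $\widetilde A=\langle c,e,a_0,b_0\rangle$ is elementary abelian of order $3^4$. In the adjoint group $\ov H_0=\widetilde H_0/Z$, let
\[
A\,=\,\widetilde A/Z\qquad\text{and}\qquad P\,=\,\langle\widetilde A,\pi,a_1,b_1\rangle/Z.
\]

\begin{lemma}\label{lem:E6}
The group $P$ has order $3^6$, and $Z(P)=[P,P]=A$. Moreover,
\begin{enumerate}
\item[(i)] $\widetilde H_0(k_0)^A=\widetilde A$, and $[P,\widetilde A]=\widetilde A^P=Z$;
\item[(ii)] $\ov H_0(k_0)^A=P$.
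\end{enumerate}
\end{lemma}

\begin{proof}
Computation in $L$ gives
\begin{gather}
[\pi,e]\,=\,c,\qquad[a_1,b_0]\,=\,c,\qquad[b_1,a_0]\,=\,c^{-1},\label{eq:comm1}\\
[\pi,a_1]\,=\,a_0,\qquad[\pi,b_1]\,=\,b_0,\qquad[a_1,b_1]\,=\,(1,\zeta,\zeta)\,=\,e^{-1}.\label{eq:comm2}
\end{gather}
The six other commutators of one of $\pi,a_1,b_1$ with one of $e,a_0,b_0$ are trivial. Hence, $A$ is central in $P$, $[P,P]=A$, and $P/A$ is generated by three commuting elements of order dividing $3$. By \eqref{eq:comm1}, the commutator pairing $P/A\times A\to Z$ is perfect. Therefore, $|P|=3^6$ and $[P,\widetilde A]=\widetilde A^P=Z$. By \eqref{eq:comm2}, the commutator map $\bigwedge^2(P/A)\to A$ is an isomorphism, so $Z(P)=A$.

The centralizer of $e$ in $\widetilde H_0$ is connected by Steinberg's theorem \cite[Th.~8.1]{S}. Its Lie algebra is $\Lie(L)$, since $e$ acts by $\zeta^{\pm1}$ on the other two summands of $\Lie(\widetilde H_0)$. So this centralizer is $L$. An element $(g_1,g_2,g_3)$ of $L$ commutes with $a_0$ and $b_0$ if and only if $[g_i,a]$ and $[g_i,b]$ are scalars independent of $i$. After multiplying it by an element of $\langle a_0,b_0\rangle$, we may assume that both scalars are $1$. Then each $g_i$ is scalar, by Schur's lemma, so the element lies in $\langle c,e\rangle$. This proves (i).

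For (ii), commutators of lifts to $\widetilde H_0$ define a homomorphism $\ov H_0(k_0)^A\to\Hom(A,Z)$, whose kernel is $A$ by (i). So $\ov H_0(k_0)^A$ has order at most $3^6$. As it contains $P$, it equals $P$.
\end{proof}

\begin{theorem}\label{thm:E6}
Let $k_0$ be an algebraically closed field of characteristic $0$, and let
\[
F_0\,=\,k_0(x,t_1,t_2,t_3)\ \subseteq\ F\,=\,k_0(x)((t_1))((t_2))((t_3)).
\]
There exist a simply connected group $\widetilde G$ and an adjoint group $\ov G$ of inner type $E_6$ over $F_0$ such that
\[
\widetilde G(F)/R\,\cong\,\Z/3\Z\qquad\text{and}\qquad\ov G(F)/R\,\cong\,(\Z/3\Z)^3.
\]
The groups $\widetilde G(F_0)/R$ and $\ov G(F_0)/R$ map onto these. Hence, the varieties of $\widetilde G$ and $\ov G$ are not retract rational, so not stably rational, over $F_0$ or over $F$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:E6}, Prop.~\ref{prop:criterion}(i) applies to $\widetilde H_0$, with $C=\widetilde A$ and $[P,C]=C^P=Z$. It applies also to $\ov H_0$, with $C=P$ and $[P,C]=C^P=A$.
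\end{proof}

Note that $\ov G$ can be taken to be the adjoint group of $\widetilde G$, and that the three $R$-equivalence classes of $\widetilde G(F)$ are represented by the three elements of its center.

\section{Solvability of $G(F)/R$}

In this section $F$ is any infinite field, of any characteristic. We first reduce questions about the order of an $R$-equivalence class to tori.

\begin{lemma}\label{lem:torus}
Let $G$ be a reductive $F$-group. Every class in $G(F)/R$ is represented in $T(F)$ for some maximal $F$-torus $T$ of $G$. If $G$ is semisimple and isotropic, then $T$ can be chosen isotropic.
\end{lemma}

\begin{proof}
Since $G$ is unirational, $RG(F)$ is Zariski dense in $G$. So each of its cosets contains a regular semisimple element, and such an element lies in a maximal $F$-torus. If $G$ is semisimple and isotropic, take opposite proper parabolic $F$-subgroups with unipotent radicals $U^-$, $U^+$ and common Levi subgroup $L$. Each class meets the open set $U^-LU^+$. As $U^\pm$ are affine spaces, each class meets $L(F)$. Now apply the first assertion to $L$, whose center contains $\mathbb G_m$.
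\end{proof}

Call a lattice $Y$ with an action of a finite group $S$ \emph{elementary} if it is a direct sum of sublattices $Y_j$ permuted by $S$ such that, for each $j$, either $Y_j$ has rank at most $2$ or its stabilizer acts on it through a cyclic group. Tori of dimension at most $2$ are rational \cite{V}, and $R$-equivalence is trivial on tori split by a cyclic extension \cite{CS}. By Weil restriction, $R$-equivalence is trivial on every torus whose cocharacter lattice is elementary.

\begin{lemma}\label{lem:transfer}
Let $T$ be an $F$-torus with cocharacter lattice $X$, let $\Theta$ be the image of the absolute Galois group of $F$ in $\Aut(X)$, and let $S$ be a Sylow $p$-subgroup of $\Theta$. Suppose that $nX\subseteq Y\subseteq X$ for an elementary $S$-sublattice $Y$ and an integer $n\ge1$. Then $T(F)/R$ is a torsion group whose $p$-primary part is killed by $n$.
\end{lemma}

\begin{proof}
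Let $K/F$ be the separable extension corresponding to $S$. The $n$-th power map of $T_K$ factors through the $K$-torus with cocharacter lattice $Y$. Hence, $g^n\in RT(K)$ for every $g\in T(F)$. Applying the norm $R_{K/F}T_K\to T$ gives $g^{n[K:F]}\in RT(F)$, and $[K:F]$ is prime to $p$.
\end{proof}

\begin{theorem}\label{thm:exponent}
Let $G$ be an absolutely almost simple $F$-group, of any isogeny type. The exponent of $G(F)/R$ divides
\begin{enumerate}
\item[(i)] $2$, if $G$ is of type $B_n$, $C_n$, $G_2$, or non-trialitarian $D_n$ with $n\ge4$;
\item[(ii)] $6$, if $G$ is of type $D_4$, $F_4$, $E_6$, or $E_7$, or is isotropic of type $E_8$;
\item[(iii)] $30$, if $G$ is anisotropic of type $E_8$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:torus} it suffices to bound the exponent of $T(F)/R$ for a maximal $F$-torus $T$, which we may take to be isotropic if $G$ is. We use the notation of Lemma~\ref{lem:transfer}. The group $\Theta$ preserves the coroot system $\Phi\subseteq X$. For type $G_2$, the lattice $X$ is itself elementary.

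For the other types in (i), choose the standard coordinates, in which $\Theta$ acts by signed permutations of $e_1,\ldots,e_n$ and $Q\subseteq X\subseteq Q^*$. Here $Q$ is the lattice of vectors in $\Z^n$ with even coordinate sum, and $Q^*=\Z^n+\Z(\frac12,\ldots,\frac12)$. The lattice $Y=2\Z^n$ is elementary and $4X\subseteq Y\subseteq X$, so there is no $p$-torsion for odd $p$. Let $p=2$. If $X\subseteq\Z^n$, take $Y=2\Z^n$; if $X=Q^*$, take $Y=\Z^n$. In the remaining cases $n$ is even. The $2$-group $S$ then preserves a partition of the indices into pairs $\{i,j\}$, and we let $Y$ be spanned by the corresponding vectors $e_i\pm e_j$. In each case $Y$ is elementary and $2X\subseteq Y\subseteq X$. This proves (i).

Now let $\Phi$ be of type $D_4$, $E_6$, $E_7$, or $E_8$, and let $Q$ be the lattice it spans; so $Q\subseteq X\subseteq Q^*$, where ${}^*$ denotes the dual lattice. This also covers type $F_4$, for which $X$ is similar to the root lattice of $D_4$ and the Weyl group is $\Aut(D_4)$. If $S$ is cyclic, take $Y=X$. The pairs $(\Phi,p)$ for which $\Aut(\Phi)$ has noncyclic Sylow $p$-subgroups are listed in the following table.
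\[
\begin{array}{c|c|c|c|c|c}
\Phi&p&\Psi&\text{number of subsystems}&Q\cap\Psi^\perp&n\\ \hline
D_4&2&4A_1&3&0&2\\
D_4&3&A_2&16&A_2(2)&6\\
E_6&2&4A_1&135&A_2(2)&6\\
E_6&3&3A_2&40&0&3\\
E_7&2&7A_1&135&0&2\\
E_7&3&3A_2&1120&\langle6\rangle&6\\
E_8&2&8A_1&2025&0&2\\
E_8&3&4A_2&11200&0&3\\
E_8&5&2A_4&12096&0&5
\end{array}
\]
The fourth column gives the number of subsystems of $\Phi$ of the type in the third. The lattice $A_2(2)$ has Gram matrix $\left(\begin{smallmatrix}4&2\\2&4\end{smallmatrix}\right)$, and $\langle6\rangle$ is spanned by a vector of square length $6$. In each row the number of subsystems is prime to $p$, so $S$ stabilizes one of them, say $\Psi$. Let $Y=\Z\Psi\oplus(Q\cap\Psi^\perp)$. This $S$-lattice is elementary: its summands have rank at most $2$, except in the last row, where $S$ acts on each $A_4$ through a group of order at most $5$. The last column gives the exponent $n$ of $Y^*/Y$. Since
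\[
Y\,\subseteq\,Q\,\subseteq\,X\,\subseteq\,Q^*\,\subseteq\,Y^*,
\]
we have $nX\subseteq Y$. As $n$ is squarefree, Lemma~\ref{lem:transfer} shows that the $p$-primary part of $T(F)/R$ is killed by $p$.

It remains to exclude $5$-torsion when $T$ is isotropic and $\Phi=E_8$. A Sylow $5$-subgroup of $\Aut(E_8)$ has order $25$ and is generated by Coxeter elements of the two components of a subsystem $2A_4$. It fixes no nonzero vector. Since $\Theta$ fixes a nonzero cocharacter, $S$ has order at most $5$, so it is cyclic.
\end{proof}

In case (i), $G(F)/R$ is therefore abelian; this includes the half-spin groups. In case (ii) we appeal to M.~Hall's theorem \cite{H} that groups of exponent dividing $6$ are locally finite.

\begin{theorem}\label{thm:solvable}
Let $G$ be a reductive group over an infinite field $F$. Write the simply connected cover of its derived group as $\widetilde G=\prod_iR_{F_i/F}G_i$, with each $G_i$ absolutely almost simple. Suppose that no $G_i$ is anisotropic of type $E_8$. Then $G(F)/R$ is solvable of derived length at most $6$, and $\widetilde G(F)/R$ has derived length at most $5$.
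\end{theorem}

\begin{proof}
We first check that a group of exponent dividing $6$ has derived length at most $5$. By Hall's theorem we may assume that it is finite, hence solvable by Burnside's theorem. Its Sylow $2$-subgroups are abelian, so it has $2$-length at most $1$, by \cite[Lemma~1.2.3]{HH}. Thus, it has a normal series with three factors, of exponents dividing $3$, $2$, and $3$. Groups of exponent $3$ are nilpotent of class at most $3$, so metabelian, and the bound follows.

By Th.~\ref{thm:exponent}, this applies to $G_i(F_i)/R$ unless $G_i$ is of type $A$. In that case $G_i(F_i)/R$ is abelian, as is well known. For, $G_i$ is the derived group of a rational group $G_i'$, namely the group of units or the unitary group of a simple algebra, and the commutator morphism $G_i'\times G_i'\to G_i$ sends all rational points into $RG_i(F_i)$. Hence, $\widetilde G(F)/R=\prod_iG_i(F_i)/R$ has derived length at most $5$.

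Finally, the commutator morphism of $G$ lifts to an $F$-morphism $G\times G\to\widetilde G$. So the derived group of $G(F)/R$ lies in the image of $\widetilde G(F)/R$.
\end{proof}

For $G$ isotropic, let $G(F)^+$ be the subgroup of $G(F)$ generated by the rational points of the unipotent radicals of the parabolic $F$-subgroups. The \emph{Whitehead group} of $G$ is $G(F)/G(F)^+$.

\begin{corollary}
Let $G$ be an isotropic, simply connected, absolutely almost simple group over an infinite field $F$. Then the Whitehead group of $G$ is solvable, and $G(F)^+$ is the fifth derived subgroup of $G(F)$.
\end{corollary}

\begin{proof}
We have $G(F)^+=RG(F)$ by \cite[Th.~7.2]{G}. By Th.~\ref{thm:solvable} this group contains the fifth derived subgroup of $G(F)$. The reverse inclusion holds because $G(F)^+$ is perfect \cite{Ti}.
\end{proof}

\section{An example}

The anisotropic groups of type $E_8$ are left out of Th.~\ref{thm:solvable}, and we do not know whether $5$-torsion can occur for them. We close by computing $G(F)/R$ for one such group.

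\begin{example}
Let $H_0$ be the group of type $E_8$ over $\C$. By \cite{A} (see also \cite{CLSS}), $H_0(\C)$ has a subgroup $A\cong(\Z/2\Z)^5$ with the following properties. Its centralizer $P$ is a special group of order $2^{15}$, so that $Z(P)=[P,P]=A$ and $P/A\cong(\Z/2\Z)^{10}$; and its normalizer acts on $A$ as $\SL_5(\mathbb F_2)$.

We verify condition (ii) of Prop.~\ref{prop:criterion}. The forms $\chi([g,h])$ on $P/A$, for $\chi\ne1$, are nonzero and are permuted transitively by the normalizer of $A$. So they all have the same rank. Suppose this rank is $2$, and let $\chi_1,\ldots,\chi_5$ be a base of the character group of $A$. The radicals of the five corresponding forms have codimension $2$ in the $10$-dimensional space $P/A$, and their intersection is $0$ as $Z(P)=A$. Hence, the first two radicals intersect in codimension $4$. But then the form attached to $\chi_1\chi_2$ has rank $4$, a contradiction.

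Thus, Prop.~\ref{prop:criterion} applies with $C=P$ and $[P,C]=C^P=A$. It yields a group $G$ of type $E_8$ over $F=\C(x)((t_1))\ldots((t_5))$ with
\[
G(F)/R\,\cong\,(\Z/2\Z)^5.
\]
This $G$ is anisotropic: by Prop.~\ref{prop:bounded} the group $G(F)$ is bounded, so $G$ contains no copy of $\mathbb G_m$.
\end{example}

\end{document}
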